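\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gevrey regularity only near the critical set]
{Well-posedness of the Prandtl equation with Gevrey regularity only near the critical set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Prandtl equation can be solved in finite regularity for monotone data, and in the Gevrey class of index $2$ for general data. We prove that Gevrey regularity is needed only where monotonicity fails. The initial datum is assumed to be Gevrey $2$ in the tangential variable and analytic in the normal variable in an arbitrarily small neighbourhood of its critical set, and to have finitely many derivatives elsewhere. The critical set is compact, has no prescribed structure and may touch the wall. We construct a local classical solution, which is unique in a corresponding class. The proof uses the subelliptic smoothing effect of the monotone region, which shields the critical set from the rough part of the datum.
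\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local solvability of the Prandtl equation, which governs a slightly viscous flow in the thin layer next to a no-slip wall. For a uniform outflow, the problem in $\Omega=\TT\times[0,\infty)$ is
\begin{equation}\label{prandtl}
\left\{\begin{array}{l}
u_t+uu_x+vu_y-u_{yy}=0,\qquad u_x+v_y=0,\\[2pt]
u|_{y=0}=v|_{y=0}=0,\qquad \lim\limits_{y\to\infty}u=1,\qquad u|_{t=0}=u_0 .
\end{array}\right.
\end{equation}
Since $v=-\int_0^yu_x$, the term $vu_y$ loses a derivative in $x$, and two remedies are known. The first is Oleinik's monotonicity condition $\partial_yu_0>0$. It gives solutions of finite regularity, by the Crocco transformation \cite{OS} or by energy methods \cite{AWXY,MW}; see \cite{XZ,JLY} for global results. Zhu and Wang \cite{ZW} recently reached nondecreasing data with degenerate critical points, which become strictly monotone at once. The second remedy is infinite smoothness in $x$. After the analytic theory \cite{SC} and the Gevrey results \cite{GM,LY}, Dietert and G\'erard-Varet \cite{DG} solved the problem for data of Gevrey class $2$ in $x$ with no structural assumption. This index matches the instability of G\'erard-Varet and Dormy \cite{GD}, in which the frequency $k$ grows like $e^{ct\sqrt k}$ around a shear flow with a nondegenerate critical point.

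That instability originates on the \emph{critical set}
\[
K=\{(x,y)\in\Omega:\ \partial_yu_0(x,y)=0\},
\]
so one may ask whether infinite smoothness is needed anywhere else. The closest result is due to Kukavica, Masmoudi, Vicol and Wong \cite{KMVW}. They treat data which are monotone on some vertical strips $I\times[0,\infty)$ and analytic in $x$ on others, and they glue the solutions by the finite speed of propagation in $x$. There is no such principle in $y$, because both the diffusion and the nonlocal term $v$ carry roughness across the layer instantly. As far as we know, if $\partial_yu_0$ changes sign along a vertical line, all existence theorems for \eqref{prandtl} require Gevrey regularity in $x$ at every height on that line.

We show that regularity near $K$ is enough. Our starting point is the observation of Li, Wu and Xu \cite{LWX} that monotonicity makes the Prandtl operator subelliptic and thereby produces Gevrey regularity. We use this effect in a collar around $K$. The following heuristic explains why it can suffice. For the model operator $\partial_t+y\partial_x-\partial_y^2$, a wave of frequency $k$ which crosses a fixed strip in time $t$ is damped by $\exp(-c/t-ck^2t^3)\le\exp(-c\sqrt k)$. This is exactly the order of the instability. The Gevrey indices above $3$ in \cite{LWX}, and the local index $3$ in \cite{CLX}, are too large for our purpose. We have to reach the index $2$, for the nonlinear equation and uniformly down to $t=0$.

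We write $f\in G^2$ on a set if $|\partial^\alpha f|\le C^{1+|\alpha|}(\alpha!)^2$ there for all $\alpha$, and $f\in G^{2,1}$ if
\[
|\partial_x^k\partial_y^lf|\le C^{1+k+l}(k!)^2\,l!\qquad\text{for all }k,l\ge0 .
\]
Neighbourhoods are relative to $\Omega$, and $C^n_b$ denotes the functions with bounded continuous derivatives up to order $n$. The decay at infinity is measured by a smooth weight $\mu(y)>0$ which tends to $0$ and satisfies $|\mu^{(j)}|\le C_j\mu$, such as $e^{-y}$ or $(1+y)^{-\gamma}$ with $\gamma>1$. Finally, $u_j$ denotes the value of $\partial_t^ju$ at $t=0$ computed from \eqref{prandtl}.

The solution will be Gevrey along curves that move with the flow. They are the level curves of the solution $\zeta$ of the linear problem
\begin{equation}\label{label}
\zeta_t+u\zeta_x+v\zeta_y-\zeta_{yy}=0,\qquad \zeta|_{y=0}=0,\qquad\zeta|_{t=0}=\zeta_0 .
\end{equation}
Here $\zeta_0$ is a small modification of $y$, fixed once and for all in Lemma \ref{lem:label}. We call a classical solution of \eqref{prandtl} on $[0,T]$ \emph{admissible} if \eqref{label} has a $C^3$ solution with $C^{-1}\le\zeta_y\le C$ such that, in the variables $(t,x,z)$ with $z=\zeta(t,x,y)$:
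\begin{enumerate}[\quad(a)]
\item $\zeta_y\in C^2_b$, and $|\partial^\alpha_{t,x,z}u|\le C\mu(z)$ for $1\le|\alpha|\le3$;
\item there are a compact set $S\subset\Omega$ and a neighbourhood $S'$ of $S$ such that $|u_z|\ge\mu(z)/C$ for $(x,z)\notin S$, and $\sup_t\|\partial_x^ku(t)\|_{L^2(S')}\le C^{1+k}(k!)^2$ for all $k$.
\end{enumerate}

\begin{theorem}\label{main}
Let $s\ge9$ be an integer. Let $u_0\in C^{7s}(\Omega)$ tend to $1$ as $y\to\infty$ and have the following properties.
\begin{enumerate}[\quad(i)]
\item For some constant $C_*$,
\[
|\partial^\alpha u_0|\le C_*\mu\quad\text{for }1\le|\alpha|\le7s,\qquad\quad |\partial_yu_0|\ge\mu/C_*\quad\text{for }y\ge C_* .
\]
\item The compatibility conditions $u_j|_{y=0}=0$ hold for $0\le j\le s+1$.
\item $u_0\in G^{2,1}$ in some neighbourhood of $K$.
\end{enumerate}
Then there is $T>0$ such that \eqref{prandtl} has a classical solution $u\in C^{s-2}([0,T]\times\Omega)$. This solution is admissible, and it is the only admissible solution.
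\end{theorem}

\begin{remark}\leavevmode

1) There is no smallness assumption. The set $K$ may be degenerate, may have many components and may meet the wall, as it does for a bubble of reversed flow. For a simple example, let $U_0(y)$ be smooth, equal to $y$ near $0$ and to $1-e^{-y}$ near infinity, and analytic near its critical points. The theorem applies to $u_0=U_0+\varphi$ for every $\varphi\in H^{65}$ with compact support in $\{y>0,\ U_0'\ne0\}$ and $|\varphi_y|<|U_0'|$ on that support. In particular, shear flows of the unstable type in \cite{GD} tolerate Sobolev perturbations on both sides of the critical line.

2) In this example, if $\varphi$ is supported below a critical line, then $u_1=U_0''+U_0'\,\partial_x\int_0^\infty\varphi\,dy$ near that line. This function is in general not smooth in $x$. The rough part of the flow thus displaces the critical line at once, which is why regularity is measured at fixed $\zeta$ rather than at fixed $y$.

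3) In view of \cite{GD}, one cannot expect to raise the index $2$ in (iii). We do not know whether the local analyticity in $y$ can be dropped. Because of this assumption, of (i) and of the uniform outflow, the theorem does not contain that of \cite{DG}. Uniqueness is asserted only among admissible solutions, with $\zeta_0$ fixed. The number of derivatives has not been optimized.

4) Several devices in the proof come from earlier work. Labels that are transported and diffused were used by Constantin \cite{Co}, and related vertical coordinates appear for magnetic and inviscid boundary layers in \cite{LXY,KM}. The Gevrey $2$ structure exposed by this coordinate is a nonlinear form of the one found with auxiliary functions in \cite{DG,LMY}. Different unknowns near and away from the critical points are used in \cite{GM}. Exponential weights which turn spatial separation into regularity are used for the inviscid limit in \cite{Ma}, and our Gevrey product estimates are of the kind used in \cite{BM}.
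\end{remark}

Section \ref{s2} deduces Theorem \ref{main} from four propositions. The smoothing effect is proved in Section \ref{s3}. Section \ref{s4} contains the estimates in finite regularity and the uniqueness proof, and Section \ref{s5} the Gevrey estimates near the critical set. The computations behind the changes of unknown are in the appendix.

\section{Proof of the main theorem}\label{s2}

Throughout, $\delta\in(0,1/12]$ is a constant depending only on $s$, chosen in Section \ref{s4}. The choice $\zeta_0=y$ would in general violate the compatibility conditions for \eqref{label}, so we correct it. The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem:label}
There is a function $\zeta_0$, of class $G^{2,1}$ near $K$, with $\zeta_0-y\in C_b^{5s-2}$ and $|\partial_y\zeta_0-1|\le\delta/8$, such that the values $\zeta_j$ of $\partial_t^j\zeta|_{t=0}$ computed from \eqref{label} vanish at $y=0$ for $0\le j\le s+1$.
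\end{lemma}

We take $(t,x,z)$ as independent variables and put $b=\zeta_y$. As shown in the appendix, \eqref{prandtl} and \eqref{label} become the local system
\begin{equation}\label{sys}
Lu=0,\qquad Lb=bu_x,\qquad\text{where }L=\partial_t+u\partial_x-b^2\partial_z^2,
\end{equation}
with $u=b_z=0$ at $z=0$. We denote its initial data by $(u^0,b^0)$. Let $\cO$ be the image under $(x,y)\mapsto(x,\zeta_0)$ of a bounded open neighbourhood of $K$, so small that $u_0$ and $\zeta_0$ are $G^{2,1}$ near its closure. Fix $Z\ge1$ with $\overline\cO\subset\{z<Z\}$. Replacing $\mu$ by a comparable weight, we assume that $\mu=1$ on $[0,Z]$.

Choose $G^2$ functions $\kappa,\chi:\Omega\to[0,1]$ with compact support in $\cO$, such that $\kappa=1$ near $\{u^0_z=0\}$, $\kappa_z=0$ at $z=0$, and $\chi=1$ near $\supp\kappa$. With a small constant $\eps_0>0$, set
\begin{equation}\label{unknowns}
h=\frac{(1-\kappa)\operatorname{sgn}u^0_z}{\mu},\qquad\Gamma=\kappa+hu_z,\qquad
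V=(r,m)=\Big(\frac{u-u^0}{\eps_0\mu},\ b\,\Gamma\Big).
\end{equation}
At $t=0$ the function $\Gamma$ is bounded above and below by positive constants. The auxiliary function $m$ equals $b$ near the critical set. Outside $\supp\kappa$ it is a fixed multiple of the vorticity $bu_z$, whose equation loses no derivative.

By a \emph{coefficient} we mean a function of $(t,x,z,p)$, defined for small $t\ge0$, which is holomorphic in $p$ in a fixed polydisc about $0\in\mathbb C^4$, real for real $p$, and bounded in $C^{2s}_b$ with respect to $(t,x,z)$. Coefficients are evaluated at $p=(D,D_z)$, where $D=(D_1,D_2)$ is the unknown. We consider operators and boundary conditions of the form
\begin{equation}\label{operator}
\cE(D)=D_t+aD_x-D_{zz}-AD_{zz}-B,\qquad D_1=\partial_zD_2=0\ \text{ at }z=0,
\end{equation}
where the scalar $a$, the matrix $A$ and the vector $B$ are coefficients such that
\begin{equation}\label{structure}
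\begin{gathered}
a\text{ is independent of }D_z,\qquad A\text{ and }B_1\text{ are independent of }\partial_zD_2,\\
B|_{p=0}=0,\qquad A_{12}=0,\qquad A_{21}|_{z=0}=0,\qquad|A|\le\delta .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:red}
For $\eps_0$ small there exist:
\begin{itemize}
\item a function $\bar V\in C_b^{2s+2}$, with the initial value given by \eqref{unknowns};
\item an operator $\cE$ satisfying \eqref{structure};
\item a function $\bar g\in C^{2s}_b$ with $\partial_t^j\bar g|_{t=0}=0$ for $j<s$;
\item an expression $\cF(D)=\cF_1\,\partial_xD_1+\cF_0$, whose coefficients $\cF_0,\cF_1$ are supported in $\supp\kappa$, are independent of $\partial_zD_2$, and satisfy $\cF_0|_{p=0}=0$.
\end{itemize}
All these functions and coefficients are $G^2$ in $(x,z)\in\cO$, uniformly in $(t,p)$. Let $D\in C^3$ be such that $(D,D_z)$ is small, and define $(u,b)$ by \eqref{unknowns} with $V=\bar V+D$. Then $b,\Gamma\ge c>0$ and, with $e_2=(0,1)$,
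\begin{equation}\label{forced}
\cE(D)=\bar g+fe_2\quad\Longleftrightarrow\quad Lu=0,\quad\Gamma\,(Lb-bu_x)=f-\cF(D).
\end{equation}
If these equations hold, the boundary conditions in \eqref{operator} imply $u=b_z=0$ at $z=0$.
\end{lemma}

We therefore look for a solution of \eqref{forced} with $f=\cF(D)$. The only loss of derivatives is in $\cF$, and it is confined to $\supp\kappa$.

\medskip\noindent\textbf{Finite regularity.}
For $T\le1$ we use the uniformly local norm
\[
\|f\|=\sup_{z_0\ge0}\big\|e^{-|z-z_0|}f\big\|_{L^2((0,T)\times\Omega)} .
\]
The \emph{weight} of $\partial_t^j\partial_x^k\partial_z^l$ is $2j+2k+l$. Let $\cH^n_T$ be the space of functions whose extension by zero to $t<0$ has all derivatives of weight at most $2n$ of finite norm, and let $\|f\|_n$ be the sum of these norms. For $n\ge3$ it is an algebra, and derivatives of weight at most $2n-3$ are continuous and bounded by $C\|f\|_n$. Moreover
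\begin{equation}\label{interp}
\|f\|_{s-1}+\|f_z\|_{s-1}\le C\sqrt T\|f\|_s,\qquad
\|f_x\|_{s-1}\le\eps\|f\|_s+C_\eps\|\partial_x^sf\|\quad(\eps>0).
\end{equation}
The constants are independent of $T$; see Section \ref{s4}.

We also need the operator $\cE^\chi$ with coefficients $\chi a,\chi A,\chi B$. It is posed on $0<z<Z$ with the additional condition $D|_{z=Z}=0$, and the norms are then taken on this interval.

\begin{proposition}\label{prop:sob}
The following holds for $\cE$ and for $\cE^\chi$, with their boundary conditions and with a constant $C_0\ge1$ depending only on $s$.
\begin{enumerate}[\quad(i)]
\item Let $R_1,R_2\ge1$, and let $T$ be small depending on $R_1,R_2$. If $\|g\|_{s-1}\le R_1$ and $\|\partial_x^sg\|\le R_2$, then $\cE(D)=g$ has a solution $D\in\cH_T^s$ with
\[
\|D\|_s\le8C_0R_1,\qquad\|\partial_x^sD\|\le\sqrt T,
\]
and the map $g\mapsto D$ is Lipschitz for the norm $\|\cdot\|$.
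\item Let $I'\Subset I$ be intervals, let $\|D\|_s,\|D'\|_s\le M$, and let $T$ be small depending on $M,I,I'$. If $\cE(D)=\cE(D')$ for $x\in I$, then $D=D'$ for $x\in I'$.
\end{enumerate}
\end{proposition}

\medskip\noindent\textbf{Smoothing at monotone points.}
The next statement is the heart of the proof. It assumes nothing about the solution outside $\mathcal N$.

\begin{proposition}\label{prop:smooth}
Let $(x_0,z_0)\in\cO$ with $z_0>0$ and $u^0_z(x_0,z_0)\ne0$. Given a neighbourhood $\mathcal N$ of this point and $M>0$, there are $T_1,C>0$ and a smaller neighbourhood $\mathcal N'$ with the following property. If $T\le T_1$ and $(u,b)$ solves \eqref{sys} in $[0,T]\times\mathcal N$, with initial data $(u^0,b^0)$ and $\|(u,b)\|_{C^5}\le M$, then
\[
|\partial^\alpha_{t,x,z}(u,b)|\le C^{1+|\alpha|}(\alpha!)^2\quad\text{on }[0,T]\times\mathcal N',\quad\text{for all }\alpha .
\]
\end{proposition}

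\medskip\noindent\textbf{The Gevrey estimate near the critical set.}
Let $\phi$ be the Fourier multiplier in $x$ with symbol $(1+|k|)^{1/2}$, and put
\[
|f|_{\rho,\nu}=\|\phi^\nu e^{\rho\phi}f\|_{L^2(\TT\times(0,Z))},\qquad\rho=\rho(t)=\rho_0-\beta t .
\]

\begin{proposition}\label{prop:gev}
There is $\rho_*\in(0,1]$ such that, given $\rho_0\in(0,\rho_*]$ and $M,R\ge1$, there are constants $C_1,\beta_0,T_2>0$ with the following property. Let $\beta\ge\beta_0$ and $T\le\min(T_2,\rho_0/(2\beta))$. If $W$ solves $\cE^\chi(W)=g$ with its boundary conditions, and
\[
\|W\|_s\le M,\qquad\int_0^T\big(|g_1|^2_{\rho,1/2}+|g_2|^2_{\rho,-1/2}\big)\,dt\le R,
\]
then
\[
\sup_{t\le T}|W|_{\rho,0}\le1,\qquad\int_0^T|\cF(W)|^2_{\rho,-1/2}\,dt\le\frac{C_1}\beta .
\]
\end{proposition}

\begin{proposition}\label{prop:uniq}
Two admissible solutions on $[0,T]$ with the same initial datum coincide.
\end{proposition}

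\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
By Proposition \ref{prop:uniq}, it remains to construct an admissible solution. We choose $\rho_0$, then $\beta$, then $T$.

\smallskip
\emph{Step 1) A covering.} For each $x\in\TT$ there is a $G^2$ function $\psi:[0,\infty)\to[0,1]$, equal to $0$ or to $1$ near $z=0$, such that $\psi=1$ near $\{z:(x,z)\in\supp\kappa\}$ and $\chi=1$ near $\{x\}\times\supp\psi$. The same $\psi$ works for all nearby $x$. Hence there are finitely many functions $\psi_i$ and open intervals $I_i'\Subset I_i''\Subset I_i$, such that the $I_i'$ cover $\TT$ and $\psi_i$ works on $\overline{I_i}$. Take $G^2$ functions $\theta_i(x)$ supported in $I_i$ and equal to $1$ on $I_i''$, and a $G^2$ partition of unity $\pi_i(x)$ subordinate to the $I_i'$. The compact set
\[
\Sigma=\bigcup_i\overline{I_i}\times\overline{\{0<\psi_i<1\}}
\]
lies in $\cO$ and meets neither $\supp\kappa$ nor the wall.

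\smallskip
\emph{Step 2) The choice of $\rho_0$.} Let $T$ be small. Consider any solution $D$ of \eqref{forced} with $\|D\|_s\le16C_0$ and with $f$ supported in $\supp\kappa$. Near $\Sigma$ we have $f=\cF(D)=0$, so $(u,b)$ solves \eqref{sys} there, with a fixed $C^5$ bound. By Proposition \ref{prop:smooth}, $D$ is $G^2$ in $(x,z)$ near $\Sigma$, with constants independent of $f$, $t$ and $T$. For $x\in I_i$ the function
\[
q_i=\cE(\psi_iD)-\psi_i\,\cE(D)
\]
vanishes outside $\Sigma$. We can therefore fix $\rho_0\le\rho_*$ and $C$, independent of $f$ and $T$, such that
\begin{equation}\label{collar}
|\theta_iq_i|_{\rho_0,1/2}+|\theta_i\psi_i\bar g|_{\rho_0,1/2}\le C .
\end{equation}
Since the symbol of $\phi$ is subadditive, we may also assume that multiplication by $\theta_i\psi_i$ or by $\pi_i$ is bounded for $|\cdot|_{\rho,-1/2}$, uniformly in $0\le\rho\le\rho_0$.

\smallskip
\emph{Step 3) An invariant set.} For $\beta T\le\rho_0/2$, let
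\[
\mathcal C=\Big\{f\in\cH^{s-1}_T:\ \supp f\subset[0,T]\times\supp\kappa,\ \ \|f\|_{s-1}\le1,\ \ \int_0^T|f|^2_{\rho,-1/2}\,dt\le1\Big\}.
\]
This set is convex, contains $0$, and is compact in $L^2$. Its elements satisfy $\|\partial_x^sf\|\le C(\rho_0)$, because $\rho\ge\rho_0/2$. Also $\|\bar g\|_{s-1}+\|\partial_x^s\bar g\|\le C\sqrt T$. For small $T$, Proposition \ref{prop:sob} with $R_1=2$ thus assigns to each $f\in\mathcal C$ a solution $D$ of \eqref{forced} with $\|D\|_s\le16C_0$ and $\|\partial_x^sD\|\le\sqrt T$.

We claim that $\cF(D)\in\mathcal C$. By \eqref{interp},
\[
\|\cF(D)\|_{s-1}\le C\big(\|D\|_{s-1}+\|D_z\|_{s-1}+\|D_x\|_{s-1}\big)\le1
\]
for small $T$. To obtain the Gevrey bound, put
\[
g^i=\theta_i\,\cE(\psi_iD)=\theta_i\psi_i(\bar g+fe_2)+\theta_iq_i .
\]
The first expression bounds $\|g^i\|_{s-1}$. The second, with \eqref{collar}, bounds $\|\partial_x^sg^i\|$ and the integral in the hypothesis of Proposition \ref{prop:gev}. These bounds are independent of $f$, $\beta$ and $T$. Let $W^i$ be the solution of $\cE^\chi(W^i)=g^i$ given by Proposition \ref{prop:sob}(i). For $x\in I_i''$ we have $\cE^\chi(\psi_iD)=\cE(\psi_iD)=g^i$, so part (ii) gives
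\begin{equation}\label{identify}
W^i=\psi_iD\qquad\text{for }x\in I_i' .
\end{equation}
Consequently $\cF(D)=\sum_i\pi_i\cF(W^i)$. Proposition \ref{prop:gev} yields $\int_0^T|\cF(D)|^2_{\rho,-1/2}\,dt\le C/\beta$, with $C$ independent of $\beta$. We fix $\beta\ge\max(C,\beta_0)$ and then take $T$ small. This proves the claim.

\smallskip
\emph{Step 4) Conclusion.} If a sequence in $\mathcal C$ converges in $L^2$, the corresponding solutions $D$ converge in $L^2_{\rm loc}$ and are bounded in $C^2$, so they converge in $C^1_{\rm loc}$. Thus $f\mapsto\cF(D)$ is continuous, and Schauder's theorem gives a fixed point. By Lemma \ref{lem:red} we obtain a solution $(u,b)\in C^{s-2}$ of \eqref{sys} with the required initial and boundary values. The formulas in the appendix turn it into a solution of \eqref{prandtl} and \eqref{label}.

Since $u=u^0+\eps_0\mu r$ with $r,b\in C_b^{s-2}$, we have $u\to1$ at infinity, and (a) holds. Outside $S=\supp\kappa$ we have $|u_z|=\mu\Gamma\ge c\mu$. Finally, \eqref{identify} and $|W^i|_{\rho_0/2,0}\le1$ give the Gevrey bound in (b) on a neighbourhood of $S$.
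\end{proof}

\section{Subelliptic estimate}\label{s3}

In this section we prove Proposition \ref{prop:smooth}. In Crocco variables the system will take the form
\begin{equation}\label{crocco}
U_t+\eta U_x=w^2U_{\eta\eta},\qquad U=(U_1,U_2),\quad w=U_1,
\end{equation}
which we treat as a perturbation of the Kolmogorov operator $\cK=\partial_t+\eta\partial_x-\partial_\eta^2$.

We need an exponential weight which is trivial near the ends of an $\eta$-interval and has Gevrey $2$ strength in the middle. To be controlled by $\cK$, its $\eta$-derivative must vanish where the symbol of $\partial_t+\eta\partial_x$ does. To be compatible with products, its exponent must be subadditive. Let $\xi=(\tau,k)\in\RR^2$ be dual to $(t,x)$, and define
\[
\sigma=\tau+\eta k,\qquad d(\eta)=(1-\eta^2)_+,\qquad\ell=d^3k-(d^3)'\sigma,\qquad
\Phi(\eta,\xi)=\big(\ell^2+d^4\sigma^2\big)^{1/4}.
\]

\begin{lemma}\label{lem:weight}
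The function $\Phi$ is even and subadditive in $\xi$, and vanishes for $|\eta|\ge1$. It satisfies $\Phi\le C|\xi|^{1/2}$ everywhere, and $\Phi\ge c|\xi|^{1/2}$ for $|\eta|\le1/2$. It is Lipschitz in $\eta$, with $|\partial_\eta\Phi|\le C|\sigma|^{1/2}$.
\end{lemma}

\begin{proof}
For fixed $\eta$, $\Phi^2$ is a seminorm in $\xi$, and it is a norm if $|\eta|<1$. This gives everything except the last assertion. Let $Q=\Phi^4$. Since $|(d^3)'|\le6d^2$, we have $|\ell|+d^2|\sigma|+d^3|k|\le CQ^{1/2}$. From $\partial_\eta\sigma=k$ we get the cancellation $\partial_\eta\ell=-(d^3)''\sigma$, and $|(d^3)''|\le Cd$. Hence
\[
\tfrac12|\partial_\eta Q|=\big|-(d^3)''\sigma\ell+2d^3d'\sigma^2+d^4\sigma k\big|\le Cd|\sigma|Q^{1/2}.
\]
For $|\eta|<1$ and $\xi\neq0$ it follows that $|\partial_\eta\Phi|\le Cd|\sigma|Q^{-1/4}\le C|\sigma|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:sub}
There are $\eps_1,C>0$ with the following property. Let $0\le\eps\le\eps_1$, $\xi\in\RR^2$, $\varphi\in H^2\cap H^1_0(-2,2)$ and $f=i\sigma\varphi-\varphi''$. Put $\|\cdot\|_\Phi=\|e^{\eps\Phi}\cdot\|_{L^2(-2,2)}$ and $\Theta=1+|k|^{2/3}+|\sigma|$. Then
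\[
\|\Theta\varphi\|_\Phi+\|\Theta^{1/2}\varphi'\|_\Phi+\|\varphi''\|_\Phi+\sup_\eta|e^{\eps\Phi}\varphi|\le C\|f\|_\Phi .
\]
\end{lemma}

\begin{proof}
Set $\varkappa=1+|k|^{2/3}$, $X^2=\|\Theta\varphi\|_\Phi^2+\|\Theta^{1/2}\varphi'\|_\Phi^2$ and $Y=\|f\|_\Phi X+\eps X^2$. Let $q(\eta)$ be real and Lipschitz, with $|q|\le\Theta$. Multiply the equation by $qe^{2\eps\Phi}\bar\varphi$ and integrate by parts. By Lemma \ref{lem:weight}, the term containing $\partial_\eta\Phi$ is at most $C\eps X^2$, so
\[
\Big|\int\big(iq\sigma|\varphi|^2+q|\varphi'|^2+q'\varphi'\bar\varphi\big)e^{2\eps\Phi}\,d\eta\Big|\le CY .
\]
The real part for $q=\varkappa$ gives $\varkappa\|\varphi'\|_\Phi^2\le CY$. The imaginary part for $q=\sigma$ and the real part for $q=|\sigma|$ give
\[
\|\sigma\varphi\|_\Phi^2+\big\||\sigma|^{1/2}\varphi'\big\|_\Phi^2\le CY+2|k|\,\|\varphi'\|_\Phi\|\varphi\|_\Phi\le C(Y+Y^{1/2}X),
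\]
because $|k|\le\varkappa^{3/2}$. The function $\tilde\varphi=e^{\eps\Phi}\varphi$ satisfies $\varkappa\|\tilde\varphi'\|_{L^2}^2\le CY$. Integrating $(\sigma|\tilde\varphi|^2)'$ gives $|k|\,\|\tilde\varphi\|_{L^2}^2\le2\|\sigma\tilde\varphi\|_{L^2}\|\tilde\varphi'\|_{L^2}$. With Poincar\'e's inequality we obtain
\[
\varkappa^2\|\varphi\|_\Phi^2\le C\big(\|\sigma\varphi\|_\Phi^2+\varkappa\|\tilde\varphi'\|^2_{L^2}\big).
\]
Altogether $X^2\le C(Y+Y^{1/2}X)$. Thus $X^2\le CY$, and $X\le C\|f\|_\Phi$ for small $\eps$. Finally $\varphi''=i\sigma\varphi-f$ and $\sup|\tilde\varphi|\le2\|\tilde\varphi'\|_{L^2}$.
\end{proof}

The next lemma is a version of the classical fact that parabolic equations can be solved sideways in the class $G^2$.

\begin{lemma}\label{lem:maj}
Let $U$ be a formal power series solution of \eqref{crocco} at a point $P$ at which $|\eta|+|U|+|w|^{-1}\le C$. Suppose that
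\begin{equation}\label{jets}
|\partial_t^j\partial_x^k\partial_\eta^lU(P)|\le C^{1+j+k+l}(2j)!\,(2k)!\,l!
\end{equation}
holds either for all indices with $j=0$, or for all indices with $l\le1$. Then it holds for all indices, with a new constant depending only on $C$.
\end{lemma}

\begin{proof}
For a series $f$ put
\[
f^\sharp(S,X,Y)=\sum_{j,k,l}|\partial_t^j\partial_x^k\partial_\eta^lf(P)|\frac{S^{2j}X^{2k}Y^l}{(2j)!\,(2k)!\,l!},
\]
and write $\ll$ for inequality of all coefficients. Then $(f_t)^\sharp=\partial_S^2f^\sharp$, $(f_x)^\sharp=\partial_X^2f^\sharp$ and $(f_\eta)^\sharp=\partial_Yf^\sharp$. Also $(fg)^\sharp\ll f^\sharp g^\sharp$, since $\binom ji\le\binom{2j}{2i}$. Solving \eqref{crocco} for $U_t$ or for $U_{\eta\eta}$, we see that $F=\sum_i(U_i-U_i(P))^\sharp$ satisfies
\[
F_{SS}\ll(C+Y)F_{XX}+(C+F)^2F_{YY},\qquad
F_{YY}\ll(C^{-1}-F)^{-2}\big(F_{SS}+(C+Y)F_{XX}\big).
\]
By hypothesis, the Cauchy data of $F$ on $S=0$ in the first case, and on $Y=0$ in the second, are majorized by convergent series depending only on $C$. We take the majorant of the trace of $F$ to vanish at the origin. Replace $\ll$ by equality in the corresponding relation, and solve with these majorants as data. The Cauchy--Kovalevskaya theorem gives a convergent solution. The right-hand sides are series with nonnegative coefficients, so this solution majorizes $F$, by induction on the power of $S$ or of $Y$.
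\end{proof}

We use two classical facts on Gevrey classes. First, $G^2$ is stable under composition and under inversion of maps with invertible differential, with bounds depending only on those of the data \cite{Ko2}. Second, Borel's theorem holds in $G^2$ \cite{Dz,Ko1}: if $|\partial^\alpha f_j|\le C^{1+j+|\alpha|}(j!\,\alpha!)^2$ near a point for all $j,\alpha$, then there is a function $f$, of class $G^2$ in all variables near $t=0$ and that point, with $\partial_t^jf|_{t=0}=f_j$ for all $j$.

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
All constants below are independent of $T$ and of the particular solution.

\smallskip
\emph{Step 1) Crocco variables.} For small $T$, $\eta=u(t,x,z)$ is a change of variable on a fixed neighbourhood of $(x_0,z_0)$. Since $Lu=0$, it transforms $L$ into $\partial_t+\eta\partial_x-w^2\partial_\eta^2$, where $w=bu_z$. We have $Lz=0$, and $Lw=0$ by \eqref{vort} below. Hence $U=(w,z)$ solves \eqref{crocco} and is bounded in $C^4$.

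The initial value of $U$ is $(\partial_yu_0,\zeta_0)$ composed with the inverse of $y\mapsto u_0(x,y)$, and it belongs to $G^{2,1}$. Indeed, a function is locally $G^{2,1}$ exactly when it has an extension which is holomorphic in $y$ and $G^2$ in $(x,\operatorname{Re}y,\operatorname{Im}y)$. Both properties survive inversion and composition.

With $\eta_0=u^0(x_0,z_0)$, the change $(x,\eta)\mapsto(x-x_0-\eta_0t,\eta-\eta_0)$ preserves \eqref{crocco} and moves our point to the origin. By the first case of Lemma \ref{lem:maj}, the time derivatives at $t=0$ computed from \eqref{crocco} satisfy \eqref{jets} near the origin. Borel's theorem gives a function $\bar U=(\bar w,\bar U_2)\in G^2$ with these time derivatives. It depends only on the initial data, and it solves \eqref{crocco} to infinite order at $t=0$.

\smallskip
\emph{Step 2) Scaling.} Let $w_*\ne0$ be the value of $w$ at the origin. For small $\lambda>0$, replace $U$ by
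\[
w_*^{-1}U(\lambda^2t/w_*^2,\ \lambda^3x/w_*^2,\ \lambda\eta),
\]
and likewise $\bar U$. This preserves \eqref{crocco}. We work in the box $|t|\le2$, $|x|\le5$, $|\eta|\le2$, and require $T_1\le\lambda^2/w_*^2$, so that $U$ is defined for $0\le t\le T'$ with some $T'\le1$. The functions
\[
\bar U-\bar U(0)\qquad\text{and}\qquad\bar R=\mathbf 1_{t>0}\,(\bar w^2\bar U_{\eta\eta}-\bar U_t-\eta\bar U_x)
\]
are smooth, with derivatives of order $\alpha$ bounded by $\lambda C^{1+|\alpha|}(\alpha!)^2$. Here $C$ is independent of $\lambda$, and $\bar w(0)=1$. The function $\Delta=\mathbf 1_{t>0}(U-\bar U)$ is $O(\lambda)$ in $C^4$ for $t\ge0$, and $\Delta=\Delta_t=0$ at $t=0$. For $t<T'$ it solves
\[
\cK\Delta=\cQ(\Delta)+\bar R,\qquad
\cQ(\Delta)=\big((\bar w+\Delta_1)^2-1\big)\Delta_{\eta\eta}+(2\bar w\Delta_1+\Delta_1^2)\,\bar U_{\eta\eta}.
\]
Let $\psi\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. Then
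\begin{equation}\label{cut}
\cK(\psi\Delta)=\cQ(\psi\Delta)+\psi\bar R+g ,
\end{equation}
where $g$ vanishes for $|\eta|\le1$ and for $t<0$. It is a polynomial in $\Delta,\Delta_\eta,\Delta_{\eta\eta}$ without constant term, so it is $O(\lambda)$ in $L^2_\eta H^2_{t,x}$. Let $\vartheta(t,x)\in G^2$ be supported in $(-2,2)\times(-5,5)$ and equal to $1$ on $[0,1]\times[-4,4]$. By a reflection in $t$, extend $\vartheta g$ from $t<T'$ to a function $\tilde g$ on $\RR^2\times(-2,2)$ which is $O(\lambda)$ in $L^2_\eta H^2_{t,x}$ and still vanishes for $|\eta|\le1$.

\smallskip
\emph{Step 3) A solution in the weighted space.} Let $\mathcal A_\eta$ be the space of functions of $(t,x)\in\RR^2$ with norm $\|(1+|\xi|^2)e^{\eps\Phi(\eta,\xi)}\hat f\|_{L^2_\xi}$. By subadditivity it is an algebra, uniformly in $\eta$. Put
\[
\|f\|_{\mathcal Y}^2=\int_{-2}^2\|f\|^2_{\mathcal A_\eta}\,d\eta,\qquad
\|f\|_{\mathcal X}=\sup_\eta\|f\|_{\mathcal A_\eta}+\|f_{\eta\eta}\|_{\mathcal Y}.
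\]
The Dirichlet problem for $i\sigma-\partial_\eta^2$ is uniquely solvable, by the Lax--Milgram theorem. By Lemma \ref{lem:sub}, $\cK$ with Dirichlet conditions at $\eta=\pm2$ has a bounded inverse $\mathcal Y\to\mathcal X$.

Fix $\eps>0$ small, depending only on $\eps_1$, on $\vartheta$ and on the constant $C$ of Step 2. Since $\Phi\le C|\xi|^{1/2}$, the functions of $(t,x,\eta)$ that multiply the monomials of $\vartheta\cQ$ are bounded in $\mathcal A_\eta$. Those in the linear terms are $O(\lambda)$, and so is $\vartheta\psi\bar R$. The rough source $\tilde g$ is also $O(\lambda)$ in $\mathcal Y$, because $\Phi=0$ on its support. On the unit ball of $\mathcal X$,
\[
\|\vartheta\cQ(f)-\vartheta\cQ(f')\|_{\mathcal Y}\le C\big(\lambda+\|f\|_{\mathcal X}+\|f'\|_{\mathcal X}\big)\|f-f'\|_{\mathcal X}.
\]
For small $\lambda$, the contraction principle gives a real solution of
\begin{equation}\label{global}
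\cK\tilde\Delta=\vartheta\cQ(\tilde\Delta)+\vartheta\psi\bar R+\tilde g,\qquad\tilde\Delta|_{\eta=\pm2}=0,\qquad\|\tilde\Delta\|_{\mathcal X}\le C\lambda .
\end{equation}
In particular $|\tilde\Delta|+|\tilde\Delta_\eta|\le C\lambda$.

\smallskip
\emph{Step 4) Identification.} In the cone $\{t<T',\ |x|<4-2t\}$ the function $\psi\Delta$ solves the equation in \eqref{global}. For $t\ge0$ this is \eqref{cut}, and for $t<0$ all terms vanish. There the difference $e=\psi\Delta-\tilde\Delta$ satisfies $\cK e=c_1e_{\eta\eta}+c_2e_1$, with
\[
c_1=\vartheta\big((\bar w+\tilde\Delta_1)^2-1\big),\qquad c_2=\vartheta\,(2\bar w+\psi\Delta_1+\tilde\Delta_1)(\psi\Delta+\bar U)_{\eta\eta}.
\]
We have $|c_1|+|\partial_\eta c_1|+|c_2|\le C\lambda$. Multiply by $e$ and integrate over the section of the cone at time $t$. The lateral terms have a favourable sign because $|\eta|\le2$. For small $\lambda$ the right-hand side is absorbed by $\int|e_\eta|^2$, using Poincar\'e's inequality. Thus $\int|e|^2\,dx\,d\eta$ is nonincreasing in $t$. It is also integrable on $(-\infty,T')$, so it vanishes. We now fix $\lambda$.

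\smallskip
\emph{Step 5) Conclusion.} On $[0,T']\times[-2,2]\times[-\frac12,\frac12]$ we have $U=\bar U+\tilde\Delta$ and $\Phi\ge c|\xi|^{1/2}$. By \eqref{global} and the Sobolev inequality in $\eta$, both $U$ and $U_\eta$ are $G^2$ in $(t,x)$ there, uniformly in $\eta$. The equation then shows that $U$ is smooth, and the second case of Lemma \ref{lem:maj} gives \eqref{jets} at every point. We undo the linear changes of variables and decrease $T_1$, so that this region contains a fixed neighbourhood at each time. Since $u$ is the inverse of $\eta\mapsto U_2$ and $b=w/u_z$, the proposition follows.
\end{proof}

\section{Energy estimates in finite regularity}\label{s4}

We first justify the properties of $\cH^n_T$ stated in Section \ref{s2}. On each unit strip in $z$, extend a function by zero to $t<0$, and by reflection of high order across $t=T$ and the ends of the strip. The embedding follows because $(1+|\tau|+|k|+\upsilon^2)^{-3}$ is integrable, where $\upsilon$ is dual to $z$. The algebra property then follows from Leibniz's formula. The second inequality in \eqref{interp} is Young's inequality for the symbols. Poincar\'e's inequality in $t$ and interpolation in $z$ show that every derivative of weight at most $2n-1$ has norm at most $C\sqrt T\|f\|_n$, which gives the first. The same bound and expansion in powers of $p$ show that, if $\|D\|_s\le M$ and $T$ is small, every coefficient $c$ satisfies
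\begin{equation}\label{mult}
\|c-c|_{p=0}\|_{s-1}\le C_M\sqrt T,\qquad\|cf\|_{s-1}\le\big(\sup|c|+C_M\sqrt T\big)\|f\|_{s-1}.
\end{equation}

We need two linear estimates, on $[0,\infty)$ or on $[0,Z]$, with a constant $C_0\ge1$ depending only on $s$. If $D\in\cH^s_T$ satisfies the boundary conditions, then
\begin{equation}\label{heat}
\|D\|_s\le C_0\big(\|D_t-D_{zz}\|_{s-1}+\|\partial_x^sD\|\big).
\end{equation}
To see this, apply $\partial_{t,x}^\alpha$ with $|\alpha|\le s-1$ to the heat equation, test with $e^{-2|z-z_0|}\partial^\alpha_{t,x}D_t$, and recover the higher normal derivatives from the equation. Next, suppose that
\[
w_t+aw_x-w_{zz}=F_0+\partial_zF_1,\qquad w|_{t=0}=0,\qquad T(1+\sup|a_x|)\le1,
\]
and that $(w_z+F_1)\cdot w=0$ on the boundary. Testing with $e^{-2|z-z_0|}w$ gives
\begin{equation}\label{energy}
T^{-1/2}\|w\|+\|w_z\|\le C_0\big(\|F_1\|+\sqrt T\|F_0\|\big).
\end{equation}
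We now fix $\delta=1/(12C_0)$.

\begin{proof}[Proof of Proposition \ref{prop:sob}]
Let $M=8C_0R_1$. Let $\mathcal B$ be the set of $D'\in\cH^s_T$ which satisfy the boundary conditions, $\|D'\|_s\le M$ and $\|\partial_x^sD'_z\|\le1$. By weak compactness, it is complete for the norm $\|D'\|+\|D'_z\|$. Denote by $a',A',B'$ the coefficients evaluated at $D'\in\mathcal B$, and consider the linear problem
\begin{equation}\label{linear}
D_t+a'D_x-D_{zz}=F,\qquad F=g+A'D'_{zz}+B' .
\end{equation}
In this proof $C$ may depend on $R_1$ and $R_2$.

\smallskip
\emph{Step 1) Bounds.} By \eqref{mult}, $\|F\|_{s-1}\le R_1+\delta M+C\sqrt T$. From \eqref{heat}, \eqref{mult} and the second inequality in \eqref{interp} we get, with $w=\partial_x^sD$,
\begin{equation}\label{tier1}
\|D\|_s\le2C_0\|F\|_{s-1}+C\|w\|\le M/2+C\sqrt T+C\|w\| .
\end{equation}
Write $\partial_x^sF=F_0+\partial_zF_1$ with $F_1=A'\partial_x^sD'_z$. Then $\|F_1\|\le\delta$, and the second component of $F_1$ vanishes at $z=0$ by \eqref{structure}. Apart from $\partial_x^sg$, each term of $F_0$ is a bounded function times a product of factors $\partial_x^j\partial_z^lD'$, with $l\le2$, $(j,l)\ne(s,2)$ and the sum of the $j$ at most $s$. Each factor has norm at most $C$. All but at most one have weight at most $s+2\le2s-3$, and are therefore bounded. Hence $\|F_0\|\le C$. In the same way $\|[\partial_x^s,a']D_x\|\le C\|D\|_s$. Now \eqref{energy} gives
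\begin{equation}\label{tier2}
T^{-1/2}\|w\|+\|w_z\|\le C_0\delta+C\sqrt T\,(1+\|D\|_s).
\end{equation}
For small $T$, \eqref{tier1} and \eqref{tier2} imply $D\in\mathcal B$ and $\|w\|\le\sqrt T$.

To construct $D$ and justify the computation, let $\Pi$ project onto finitely many Fourier modes in $x$, and consider
\[
D_t+\theta\,\Pi(a'D_x)-D_{zz}=\Pi F,\qquad D=\Pi D,\qquad0\le\theta\le1 .
\]
For an arbitrary $F\in\cH^{s-1}_T$, the argument above with $F_1=0$ gives $\|D\|_s\le C_\Pi\|F\|_{s-1}$, for a time $T$ independent of $\Pi$ and $\theta$. The method of continuity, starting from the heat equation, gives a solution for $\theta=1$. For our $F$ it satisfies \eqref{tier1} and \eqref{tier2} uniformly in $\Pi$. A weak limit solves \eqref{linear}, and it is unique by \eqref{energy}.

\smallskip
\emph{Step 2) Contraction.} Consider two pairs $(D',g)$, and denote differences by a tilde. Since $\mathcal B$ is bounded in $C^2_b$,
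\[
\tilde D_t+a'\tilde D_x-\tilde D_{zz}=\partial_z(A'\tilde D'_z)+O(|\tilde D'|+|\tilde D'_z|)+\tilde g .
\]
By \eqref{energy},
\[
\|\tilde D\|+\|\tilde D_z\|\le(C_0\delta+C\sqrt T)\big(\|\tilde D'\|+\|\tilde D'_z\|\big)+C_0\|\tilde g\| .
\]
So $D'\mapsto D$ is a contraction of $\mathcal B$, and its fixed point is Lipschitz in $g$. This proves (i).

\smallskip
\emph{Step 3) Finite speed of propagation.} In case (ii), $w=D-D'$ satisfies
\[
w_t+aw_x-w_{zz}=\partial_z(Aw_z)+O(|w|+|w_z|)\qquad\text{for }x\in I .
\]
Test with $e^{-2z}w$ over the interval obtained by moving both ends of $I$ inward with speed $\sup|a|$. The lateral terms have a favourable sign, and $|A|\le1/12$. Gronwall's lemma gives $w=0$ on that interval, which contains $I'$ for small $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
Each solution gives, in its own variable $z$, a solution of \eqref{sys} with data $(u^0,b^0)$. Since $y=\int_0^zb^{-1}$, it suffices to show that these two solutions of \eqref{sys} agree. By continuity it is enough to prove that, if they agree at a time $t_0<T$, they agree slightly beyond it.

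The zeros of $u_z(t_0)$ form a compact set which lies in the set $S$ of each solution. Choose a new cutoff $\kappa$ as in Section \ref{s2}, equal to $1$ near these zeros and supported in the interior of both sets $S'$. Define $h,\Gamma,V$ by \eqref{unknowns}, with $\operatorname{sgn}u_z(t_0)$ in place of $\operatorname{sgn}u^0_z$. By (a) and (b), both solutions have $V\in C^2_b$ and $\Gamma\ge c$ for $t$ near $t_0$. Also $r=m_z=0$ at the wall. By \eqref{eqr} and \eqref{eqm}, the difference $\tilde V=(\tilde r,\tilde m)$ satisfies
\[
|L\tilde r|\le C(|\tilde V|+|\tilde r_z|),\qquad
|L\tilde m-A_{21}\tilde r_{zz}|\le C\big(|\tilde V|+|\tilde V_z|+|\partial_x(\kappa\tilde r)|\big).
\]
Here $L$ and $A_{21}$ are those of the first solution. The function $A_{21}$ is Lipschitz in $z$ and vanishes at the wall.

Let $\|\cdot\|_e$ be the norm of $L^2(\Omega,e^{-z}dx\,dz)$, and put $E=n^2\|\tilde r\|_e^2+\|\tilde m\|_e^2$. For large $n$ the dissipation $c(n^2\|\tilde r_z\|_e^2+\|\tilde m_z\|_e^2)$ absorbs the cross term $C\|\tilde r_z\|_e\|\tilde m_z\|_e$. Since $n^2\|\tilde r\|_e\|\tilde m\|_e\le nE$, the energy estimate reads
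\[
E'\le CnE+C\|\partial_x(\kappa\tilde r)\|_e\|\tilde m\|_e .
\]
By (b), $\kappa\tilde r$ is Gevrey $2$ in $x$. Splitting its Fourier series at $|k|=n^2$ gives $\|\partial_x(\kappa\tilde r)\|_e\le n^2\|\tilde r\|_e+Ce^{-cn}$. Hence $E'\le CnE+Ce^{-2cn}$, and $E(t)\le Ce^{n(C(t-t_0)-2c)}$. Letting $n\to\infty$ shows that $\tilde V=0$ for $t$ slightly larger than $t_0$.
\end{proof}

\section{Gevrey estimates of the nonlinear terms}\label{s5}

We now prove Proposition \ref{prop:gev}. The function $W$ is not yet known to be Gevrey, so we replace the symbol of $\phi$ by
\[
\phi(k)=\min(1+|k|,N)^{1/2},\qquad1\le N\le\infty .
\]
We write $|\cdot|_\nu$ for the resulting norm $|\cdot|_{\rho,\nu}$, where $\rho_0/2\le\rho\le\rho_0\le1$. Constants may depend on $\rho_0,M,R$, but not on $N,\beta,T$. We also use the submultiplicative norm with half the radius,
\[
|f|_*=\sum_ke^{\rho\phi(k)/2}\sup_z|\hat f(k,z)| .
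\]
Let $\Lambda$ be the multiplier with symbol $1+|k|$, and let $\mathsf M_\nu=\phi^\nu e^{\rho\phi}$.

\begin{lemma}\label{lem:prod}
For $|\nu|\le2$ we have $|fg|_\nu\le C(|f|_*|g|_\nu+|g|_*|f|_\nu)$. For $\nu\in\{0,1\}$ there are bilinear Fourier multipliers $\mathsf C,\mathsf R$ in $x$ such that
\[
\mathsf M_\nu(fg)=f\,\mathsf M_\nu g+\mathsf C(f,g)+\mathsf R(f,g)
\]
and, for $|\nu'|\le1$,
\[
\|\phi^{\nu'}\mathsf C(f,g)\|_{L^2}\le C|f_x|_*\,|\Lambda^{-1}g|_{\nu+\nu'+1},\qquad
\|\phi^{\nu'}\mathsf R(f,g)\|_{L^2}\le C|g|_*\,|f|_{\nu+\nu'} .
\]
\end{lemma}

\begin{proof}
As a function of $|k|$, $\phi$ is concave, nondecreasing and at least $1$, and $\phi(2l)\le\sqrt2\phi(l)$. Hence, for $0<|l|\le|k|$,
\[
\phi(k+l)\le\phi(k)+(\sqrt2-1)\phi(l),\qquad|\phi(k+l)-\phi(k)|\le\frac{|l|}{|k|}\phi(k),
\]
and the ratio $\phi(k+l)/\phi(k)$ and its inverse are at most $2\phi(l)$. Since $\sqrt2-1<1/2$, any fixed power of $\phi(l)$ can be absorbed in the exponential. We obtain
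\[
\mathsf M_\nu(k+l)\le Ce^{\rho\phi(l)/2}\,\mathsf M_\nu(k),\qquad
\phi(k+l)^{\nu'}|\mathsf M_\nu(k+l)-\mathsf M_\nu(k)|\le C\frac{|l|}{|k|}e^{\rho\phi(l)/2}\,\mathsf M_{\nu+\nu'+1}(k).
\]
The first bound and Young's inequality give the product estimate. In $[\mathsf M_\nu,f]g$, let $l$ and $k$ be the frequencies of $f$ and $g$. Let $\mathsf C$ be the part with $|l|\le|k|$, and $\mathsf R$ the rest. The second bound gives the estimate for $\mathsf C$. For $|l|>|k|$ we exchange the roles of $k$ and $l$ and use $\mathsf M_\nu(k)\le\mathsf M_\nu(l)$. This bounds the symbol of $\phi^{\nu'}\mathsf R$ by $Ce^{\rho\phi(k)/2}\mathsf M_{\nu+\nu'}(l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gev}]
In this proof $a,A,B$ denote the coefficients of $\cE^\chi$. We give $W_1$ half a derivative more than $W_2$. Let $\nu_1=1$, $\nu_2=0$, and
\[
E=\sum_i|W_i|^2_{\nu_i},\qquad H=\sum_i|W_i|^2_{\nu_i+1/2},\qquad J=\sum_i|\partial_zW_i|^2_{\nu_i},\qquad X=1+H^{1/2}+J^{1/2}.
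\]
Take $N<\infty$, so that $E$ is continuous and $E(0)=0$. We work on an interval $[0,t_1]$ on which $E\le1$.

\smallskip
\emph{Step 1) The coefficients.} The derivative $\partial_t\partial_x^5\partial_z^6$ has weight $18\le2s$, so $\|W(t)\|_{H^5_xH^6_z}\le C\sqrt T$. For $j\le1$ and $l\le2$, interpolation of $H^3_z$ between $L^2_z$ and $H^6_z$ gives
\begin{equation}\label{low}
|\partial_x^j\partial_z^lW|_*\le C\sum_k(1+|k|)\big(e^{\rho\phi(k)}\|\hat W(k)\|_{L^2_z}\big)^{1/2}\|\hat W(k)\|^{1/2}_{H^6_z}\le CT^{1/4}.
\end{equation}
Let $c=\sum_\gamma c_\gamma(t,x,z)p^\gamma$ be one of $a,A,B,\cF_0,\cF_1$. It is $G^2$ on $\TT\times[0,Z]$. By Cauchy's inequalities there is $\rho_*\in(0,1]$, depending only on these coefficients, such that
\[
|\hat c_\gamma(t,k,z)|+|\partial_z\hat c_\gamma(t,k,z)|\le C^{1+|\gamma|}e^{-2\rho_*|k|^{1/2}}.
\]
If $T_2$ is small, \eqref{low} and Lemma \ref{lem:prod} allow us to sum the series at $p=(W,W_z)$. The composite function satisfies $|c|_*+|c_x|_*+|c_z|_*+|c_{xz}|_*\le C$. For $\nu\in\{0,\frac12\}$ it also satisfies $|c|_\nu\le C(1+|p|_\nu)$, where only those components of $p$ occur on which $c$ depends. Only $B_2$ depends on $\partial_zW_2$. Therefore
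\begin{equation}\label{coef}
|a|_{1/2}+|A|_{1/2}+|B_1|_{1/2}+|B_2|_0+|\cF_0|_0+|\cF_1|_0\le CX .
\end{equation}

\smallskip
\emph{Step 2) The energy inequality.} Since $\rho'=-\beta$,
\[
\tfrac12E'+\beta H+J=\sum_i\Big\langle\mathsf M_{\nu_i}\Big(-a\,\partial_xW_i+\sum_{j\le i}A_{ij}\partial_z^2W_j+B_i+g_i\Big),\ \mathsf M_{\nu_i}W_i\Big\rangle .
\]
We decompose the products $a\,\partial_xW_i$ and $A_{ij}\partial_z^2W_j$ by Lemma \ref{lem:prod}.

(a) The terms $B_i$ and the remainders $\mathsf R$ contribute at most $CXH^{1/2}$. For $\mathsf R$ we use $\nu'=-1/2$, \eqref{low} and \eqref{coef}.

(b) The term $a\,\partial_x\mathsf M_{\nu_i}W_i$ contributes at most $CE\le CH$, after integration by parts in $x$. With $\nu'=-1/2$, the term $\mathsf C(a,\partial_xW_i)$ also contributes at most $CH$.

(c) We integrate the three terms $A_{ij}\mathsf M_{\nu_i}\partial_z^2W_j$ by parts in $z$. There are no boundary terms, since $W_1$, $\partial_zW_2$ and $A_{21}$ vanish at $z=0$ and $W$ vanishes at $z=Z$. As $\nu_i\le\nu_j$, they contribute at most $3\delta J+CJ^{1/2}H^{1/2}$.

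(d) We write $\mathsf C(A_{ij},\partial_z^2W_j)=\partial_z\mathsf C(A_{ij},\partial_zW_j)-\mathsf C(\partial_zA_{ij},\partial_zW_j)$ and integrate the first part by parts in the same way. Taking $\nu'=0$ and using $\phi\le\Lambda^{1/2}$, we bound these terms by
\[
C\,|\Lambda^{-1/2}\partial_zW_j|_{\nu_i}\,(J^{1/2}+H^{1/2})\le(\eps J^{1/2}+C_\eps)(J^{1/2}+H^{1/2})
\]
for any $\eps>0$. Here the low frequencies are estimated by $\|W\|_s\le M$.

(e) The source contributes at most $C\gamma(t)H^{1/2}$, where $\gamma=|g_1|_{\rho,1/2}+|g_2|_{\rho,-1/2}$ is computed with $N=\infty$. Indeed $q\mapsto q^{\pm1/2}e^{\rho q}$ is comparable on $[1,\infty)$ to an increasing function.

Since $3\delta\le1/4$, we arrive at
\[
\tfrac12E'+\beta H+\tfrac12J\le C(1+H)+C\gamma H^{1/2}.
\]
For large $\beta$ this gives $E'+\beta H+J\le C+C\gamma^2/\beta$. As $T\le1/\beta$,
\begin{equation}\label{gevfinal}
\sup_{[0,t_1]}E+\int_0^{t_1}(\beta H+J)\,dt\le\frac C\beta .
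\end{equation}

\smallskip
\emph{Step 3) Conclusion.} For large $\beta_0$ the right-hand side of \eqref{gevfinal} is less than $1$, so we may take $t_1=T$ by continuity. Monotone convergence gives \eqref{gevfinal} for $N=\infty$, and Step 1 then holds for $N=\infty$ as well. Now $|\partial_xW_1|_{-1/2}\le|W_1|_{3/2}\le H^{1/2}$. By Lemma \ref{lem:prod}, \eqref{low} and \eqref{coef}, we get $|\cF(W)|_{-1/2}\le CX$. Finally $\int_0^TX^2\,dt\le C/\beta$ by \eqref{gevfinal}.
\end{proof}

\section{Appendix}\label{s6}

\noindent\textbf{The change of variable.}
Let $P=\partial_t+u\partial_x+v\partial_y-\partial_y^2$. Let $z=\zeta(t,x,y)$ be any vertical coordinate with $\zeta|_{y=0}=0$ and $b=\zeta_y>0$, and let $y=Y(t,x,z)=\int_0^zb^{-1}$ be its inverse. The chain rule gives
\[
Pf=Lf+(P\zeta)f_z,\qquad P\zeta=b\,(v-Y_t-uY_x-b_z),
\]
where the derivatives on the right are taken in the variables $(t,x,z)$. Thus $P\zeta=0$ means
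\begin{equation}\label{vformula}
v=Y_t+uY_x+b_z .
\end{equation}
In that case $Pu=Lu$, we have $v=b_z$ at the wall, and the divergence of $(u,v)$ in the original variables equals
\[
u_x-bY_xu_z+bv_z=u_x-b^{-1}Lb .
\]
So \eqref{prandtl} and \eqref{label} imply \eqref{sys} and its boundary conditions. Conversely, a solution of \eqref{sys} with these boundary conditions gives a solution of the equations and wall conditions in \eqref{prandtl} and \eqref{label}, with $Y=\int_0^zb^{-1}$ and $v$ defined by \eqref{vformula}.

\begin{proof}[Proof of Lemma \ref{lem:label}]
With $v_i=-\int_0^y\partial_xu_i$, the recursion is
\[
\zeta_{j+1}=\partial_y^2\zeta_j-\sum_{i\le j}\binom ji\big(u_i\partial_x\zeta_{j-i}+v_i\partial_y\zeta_{j-i}\big).
\]
Thus $\zeta_j$ is $\partial_y^{2j}\zeta_0$ plus a combination of the $\partial_x^k\partial_y^l\zeta_0$ with $l<2j$ and $k+l\le2j$. If the Taylor polynomial of $\zeta_0$ at the wall is $y+\sum_{j=1}^{s+1}c_j(x)y^{2j}$, the conditions $\zeta_j|_{y=0}=0$ determine the $c_j$ one after another. Each $c_j$ is a polynomial in the traces of the derivatives of $u_0$ of order at most $2j$. So $c_j\in C^{5s-2}$, and $c_j$ is $G^2$ in a neighbourhood of $K_0=\{x:(x,0)\in K\}$.

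Let $\theta\in G^2(\TT)$ be supported in that neighbourhood and equal to $1$ near $K_0$. Let $\psi\in C_0^\infty(\RR)$ equal $1$ near $0$. Put
\[
\zeta_0=y+\Big(\theta(x)e^{-(\lambda y)^{2s+4}}+(1-\theta(x))\psi(\lambda y)\Big)\sum_{j=1}^{s+1}c_j(x)y^{2j}.
\]
This function has the required Taylor polynomial, and $\partial_y\zeta_0=1+O(1/\lambda)$. For large $\lambda$ the term containing $\psi$ vanishes near $K$, so $\zeta_0$ is $G^{2,1}$ there.
\end{proof}

\noindent\textbf{The equation for the auxiliary function.}
By \eqref{unknowns}, the equation $Lu=0$ is equivalent to
\begin{equation}\label{eqr}
Lr=N_1,\qquad N_1=\frac{b^2(u^0_{zz}+\eps_0\mu''r+2\eps_0\mu'r_z)-uu^0_x}{\eps_0\mu}.
\end{equation}
Differentiating $Lu=0$ gives $Lu_z=-u_zu_x+2bb_zu_{zz}$. Hence the vorticity $\omega=bu_z$ satisfies
\begin{equation}\label{vort}
L\omega=u_z\,Lb+b\,Lu_z-2b^2b_zu_{zz}=u_z\,(Lb-bu_x).
\end{equation}
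For $m=\kappa b+h\omega$ we deduce
\[
Lm=\Gamma\,(Lb-bu_x)+\kappa bu_x+b\,L\kappa+\omega\,Lh-2b^2(\kappa_zb_z+h_z\omega_z).
\]
Substitute $b=m/\Gamma$. The terms containing $u_{zz}$ in $b_z$ and in $\omega_z$ are $-bhu_{zz}/\Gamma$ and $b\kappa u_{zz}/\Gamma$. Therefore
\begin{equation}\label{eqm}
Lm=\Gamma\,(Lb-bu_x)+\kappa bu_x+A_{21}r_{zz}+N_2,\qquad A_{21}=\frac{2\eps_0\mu b^3}{\Gamma}(h\kappa_z-\kappa h_z).
\end{equation}
The functions $u,b,A_{21},N_1,N_2$ are polynomials in $r,m,r_z,m_z$ and $1/\Gamma$, where $\Gamma=\kappa+hu^0_z+\eps_0h(\mu r)_z$. Only $N_2$ contains $m_z$. The derivatives of $u^0$ of positive order are $O(\mu)$, while $h$ and its derivatives are $O(1/\mu)$. So the functions of $(x,z)$ occurring in these polynomials lie in $C_b^{5s-4}$, and for the cutoff of Section \ref{s2} they are $G^2$ on $\cO$.

At the wall $\kappa_z=h_z=0$, so $A_{21}=0$. If $Lu=0$ and $u|_{z=0}=0$, then $u_{zz}=0$ and $\Gamma_z=0$ at the wall. There the condition $m_z=0$ is then equivalent to $b_z=0$.

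\begin{proof}[Proof of Lemma \ref{lem:red}]
Put $\mathcal P(V)=(Lr-N_1,\ Lm-A_{21}r_{zz}-N_2)$. By \eqref{eqr} and \eqref{eqm}, for any function $F$,
\[
\mathcal P(V)=Fe_2\quad\Longleftrightarrow\quad Lu=0,\quad\Gamma\,(Lb-bu_x)=F-\kappa bu_x .
\]
Let $V^{(j)}$ be the time derivatives at $t=0$ computed from $\mathcal P(V)=\kappa bu_xe_2$. Each step of the recursion costs two derivatives, so $V^{(j)}\in C_b^{5s-3-2j}$, and $V^{(j)}$ is $G^2$ on $\cO$. Let $\bar V=\sum_{j\le s}t^jV^{(j)}/j!$, and let $(\bar u,\bar b)$ correspond to $\bar V$ by \eqref{unknowns}. Define
\[
\cE(D)=\mathcal P(\bar V+D)-\mathcal P(\bar V),\qquad\cF(D)=\kappa(bu_x-\bar b\bar u_x),\qquad\bar g=\kappa\bar b\bar u_xe_2-\mathcal P(\bar V).
\]
Then \eqref{forced} holds, and $\bar g$ and $\cF$ have the stated properties. The operator $\cE$ has the form \eqref{operator} with
\[
a=u,\qquad A=\begin{pmatrix}b^2-1&0\\A_{21}&b^2-1\end{pmatrix}.
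\]
At $t=0$, $p=0$ we have $|b^2-1|\le\delta/3$, and $|A_{21}|\le\delta/3$ if $\eps_0$ is small. On a short time interval and a small polydisc, $b$ and $\Gamma$ stay away from zero and $|A|\le\delta$. The other conditions in \eqref{structure} follow from the description of $N_1,N_2,A_{21}$ above.

It remains to check that $\bar V$ satisfies the boundary conditions in \eqref{operator}. Consider $\sum_{j\le s+1}t^ju_j/j!$ and $\sum_{j\le s+1}t^j\zeta_j/j!$, with $v$ given by the divergence condition. By hypothesis (ii) and Lemma \ref{lem:label}, they vanish at the wall. They solve the evolution equations in \eqref{prandtl} and \eqref{label} up to errors $O(t^{s+1})$. Make the change of variable with these polynomials near the wall. The resulting pair $(r,m)$ satisfies $\mathcal P(V)=\kappa bu_xe_2$ and $r|_{z=0}=m_z|_{z=0}=0$, again up to $O(t^{s+1})$. Its time derivatives of order $j\le s$ at $t=0$ are therefore the $V^{(j)}$, and they satisfy the boundary conditions.
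\end{proof}

\end{document}
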